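# Irreducibility of equisingular families of plane curves: the optimal exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the irreducible plane curves of degree $d$ with prescribed topological singularity types form an irreducible family whenever the total Milnor number is at most $d^2/24$. This answers the question of Greuel, Lossen and Shustin on asymptotically proper irreducibility conditions in the topological case. For analytic types we show that no such linear bound exists: irreducibility holds if $\sum\mu^{5/3}\le d^2/160$, and the exponent $5/3$ is optimal. The best previous exponent was $2$ in both cases.

## 1. Introduction

We work over $\mathbb C$. Let $S_1,\dots,S_r$ be plane curve singularity types, all topological or all analytic, with Milnor numbers $\mu_i$. Let $V=V_d(S_1,\dots,S_r)$ be the family of irreducible plane curves of degree $d$ with exactly these singularities.

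The expected dimension of $V$ is $N-\sum\tau'_i$, where $N=d(d+3)/2$. Here $\tau'$ is the Tjurina number $\tau$ for an analytic type, and $\tau^{es}=\mu-\text{modality}$ for a topological type. The family is *T-smooth* at a point if it is smooth of the expected dimension there.

### Known results

For nodes, $V$ is irreducible by Harris [Ha]. Zariski's sextics with six cusps show that $V$ can be reducible. To our knowledge, the best general criterion is due to Greuel, Lossen and Shustin [GLS1], who improved earlier work of Shustin and Barkats. It says that $V$ is irreducible or empty if $\max\tau_i'\le\frac25d-1$ and

$$\tfrac{25}{2}\,\#(\text{nodes})+18\,\#(\text{cusps})+\tfrac{10}{9}\sum_{\tau_i'\ge3}(\tau'_i+2)^2<d^2. \tag{1}$$

Keilen [Ke] proved criteria of the same quadratic shape on other surfaces.

For one singular point, (1) allows only $\mu=O(d)$. In contrast, Shustin [Sh] proved for both kinds of types that

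$$V\neq\emptyset\quad\text{if}\quad \sum\mu_i\le\tfrac19(d^2-2d+3), \tag{2}$$

while $V=\emptyset$ if $\sum\mu_i>(d-1)^2$. Greuel, Lossen and Shustin [GLS1, GLS3] asked for an irreducibility condition that is likewise *asymptotically proper*, that is, optimal up to an absolute constant.

### New results

**Theorem A.** *Let $S_1,\dots,S_r$ be topological types with $\sum\mu_i\le d^2/24$. Then $V$ is non-empty, irreducible, unirational and generically T-smooth.*

For every choice of types, the conclusion fails once $\sum\mu_i>(d-1)^2$. So the condition is asymptotically proper. Every reducible family lies in the window $d^2/24<\sum\mu_i\le(d-1)^2$. This window does contain infinite series of reducible families, with cusps [GLS1] and with ordinary multiple points [GLS2].

Theorem A also shows that there are no Zariski pairs of irreducible curves with total Milnor number at most $d^2/24$.

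**Theorem B.** *Let $S_1,\dots,S_r$ be analytic types with*
$$\sum\mu_i\le d^2/160\qquad\text{and}\qquad\sum\mu_i^{5/3}\le d^2/16 .$$
*Then $V$ is non-empty, irreducible and generically T-smooth.*

**Theorem C.** *Let $n\ge40$ and $t\ge1$, and put $d=n^3t$ and $r=5nt^2$. Let $S$ be the analytic type of $x^{n^2}+y^{2n}$, with Milnor number $\mu$. Then $V_d(r\cdot S)$ has components of different dimensions, although*
$$r\mu<10d^2/n^2\le d^2/160\qquad\text{and}\qquad r\mu^{5/3}<16\,d^2 .$$

Letting $n\to\infty$, we see that no condition $\sum\mu_i^\theta\le cd^2$ with $\theta<5/3$ and $c>0$ implies irreducibility for analytic types.

We do not claim optimal constants, and (1) is better for some small singularities, including nodes and cusps. Theorem B is sharp in its exponent, not for each individual analytic type.

### Method

We follow the strategy of Ciliberto and Dedieu [CD] for nodal curves on K3 surfaces. They send a curve to its set of nodes. There is one *standard* component, and any other component has a positive *excess*. The excess produces a special linear series on the normalization, which is then ruled out. A similar fibration and dimension count underlies [GLS1], from which we also take the use of Davis' theorem, an idea of Barkats.

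We send a curve to its whole cluster of infinitely near singular points, and we represent the special series by rational $2$-forms. The main new step is Lemma 6, a residue computation in the spirit of the Reiss relation. It forces many infinitely near points onto a curve of small degree, and this costs more parameters than the excess provides.

## 2. Preliminaries

Throughout, $s=d+3$, and $C=\{f=0\}$ is a singular irreducible curve of degree $d$. We use standard facts on infinitely near points [CA] and on contact equivalence [GLS4].

By [GLS1, Prop. 1.1], every component of $V$ has at least the expected dimension. Moreover, $V$ is T-smooth at $C$ if the equisingularity scheme of $C$ (the Tjurina scheme, for analytic types) imposes independent conditions in degree $d$.

### 2.1. Clusters

Let $\pi:X\to\mathbb P^2$ be the minimal sequence of blow-ups making the strict transform $\tilde C$ smooth and the total transform a normal crossing divisor. Let $K$ be the cluster of blown-up points, and let $m_q$ be the multiplicity of $C$ at $q\in K$. Then $\tilde C\sim dH-\sum m_qE_q$, where the $E_q$ are the total exceptional divisors.

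A point of $K$ is one of the following:

- a *root*, if it is a point of $\mathbb P^2$;
- *free*, if it lies on exactly one exceptional curve;
- a *satellite*, if it lies on two exceptional curves.

A *subcluster* $K'\subset K$ is a subset closed under taking predecessors. Let $\rho(K')$ be its number of roots and $c(K')$ its number of non-satellite points. For a plane curve $B$, possibly non-reduced, let $K_B$ be the subcluster of points lying on the strict transforms of $B$. Put $c(B)=c(K_B)$.

Let $\mathcal K$ and $\mathcal K'$ be the varieties of labelled clusters with the same proximity relations as $K$ and $K'$ [Ro, KP]. They are built one point at a time. A root varies in an open subset of $\mathbb P^2$, a free point varies in an open subset of $\mathbb P^1$, and a satellite is determined. So these varieties are smooth, irreducible and rational, the forgetful map $\mathcal K\to\mathcal K'$ is smooth, and

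$$\dim\mathcal K'=c(K')+\rho(K'). \tag{3}$$

The ideal $\pi_*\mathcal O_X(-\sum m_qE_q)$ defines a scheme $Z_K\subset C$ of length $\ell=\sum m_q(m_q+1)/2$. It contains the equisingularity scheme, and it varies flatly over $\mathcal K$ [GLS1, KP]. Hence
$$\mathcal J=\{(K,C)\in\mathcal K\times|dH| : Z_K\subset C\}$$
is the zero scheme of a section of a vector bundle of rank $\ell$.

Let $\mathcal J^\circ\subset\mathcal J$ be the open set where $\pi^*C-\sum m_qE_q$ is smooth, irreducible and transversal to the reduced exceptional divisor. It maps with finite fibres onto the family of curves with the same topological types as $C$.

**Lemma 1.** *Let $W\subset\mathcal J^\circ$ be an irreducible subvariety and let $(K,C)\in W$ be very general. Let $K'=K_B$ for a curve $B$ of degree $b$. Then the image of $W$ in $\mathcal K'$ has dimension at most $b(b+3)/2+\rho(K')$.*

*Proof.* On a fixed curve, a root has one parameter and every later point has finitely many possible positions. So the clusters in $\mathcal K'$ that lie on some curve of degree $b$ form a constructible set of at most the stated dimension. As $(K,C)$ is very general, $W$ maps into the closure of this set. ∎

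### 2.2. Two numerical lemmas

Let $z$ be a root at which $C$ has $\beta_z$ branches. Summing the proximity relations gives
$$\sigma_z:=\sum_{q\text{ satellite over }z}m_q=m_z-\beta_z .$$
Put $\hat m_z=m_z+\sigma_z$ for roots, and $\hat m_q=m_q$ for all other points. Let $M=\sum\hat m_q^2$. Write $M_z$ and $\ell_z$ for the contributions of the singular point $z$ to $M$ and $\ell$. Clearly $\ell_z\le M_z$.

**Lemma 2.** $M_z+\ell_z\le8\mu_z$.

*Proof.* Drop the index $z$. We have $2\delta=\sum m_q(m_q-1)$. Put $\varepsilon=2\delta-m(m-1)\ge0$. Milnor's formula gives $\mu=(m-1)^2+\sigma+\varepsilon$.

A free point of $K$ of multiplicity $1$ is followed by a satellite in $K$. So at most $2\sigma$ points have multiplicity $1$, and $\sum m_q\le m+\varepsilon+2\sigma$. Therefore
$$M+\ell=3\delta+2\sum m_q+2m\sigma+\sigma^2\le\tfrac32m(m-1)+2m+\sigma(2m+\sigma-4)+8\sigma+\tfrac72\varepsilon .$$
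Put $x=m-1\ge1$. Since $\sigma\le x$, the first three terms on the right add up to at most $\frac92x^2+\frac32x+2\le8x^2$. ∎

**Lemma 3.** *Let $(n_q)_{q\in K}$ be non-negative integers such that $n_q=0$ for all $q$ over a root $z$ whenever $n_z=0$. Let $\nu$ be the number of non-satellite points with $n_q=1$, and let $T=\sum n_q(n_q-1)$. Then*
$$\sum m_qn_q\le\sqrt{M(\nu+2T)} .$$
*The same holds over a single root $z$, with $M_z$ in place of $M$.*

*Proof.* Put $n'_q=\max(n_q-1,0)$ for satellites and $n'_q=n_q$ otherwise. The definition of $\hat m_z$ gives $\sum m_qn_q\le\sum\hat m_qn'_q$. Also $\sum (n'_q)^2\le\nu+2T$. Apply Cauchy–Schwarz. ∎

Write $e_q(B)$ for the multiplicity at $q$ of the strict transform of $B$. If $B$ is reduced and irreducible of degree $b$, then Lemma 3 and the genus formula give

$$\sum m_qe_q(B)\le\sqrt{M\bigl(c(B)+2(b-1)(b-2)\bigr)} . \tag{4}$$

### 2.3. The excess is carried by a curve of small degree

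Let $Z\subset\mathbb P^2$ be a finite scheme. Let $\gamma_Z$ be the first difference of its Hilbert function, and let $a$ be the least degree of a curve containing $Z$. Then $\gamma_Z(i)=i+1$ for $0\le i<a$, and $\gamma_Z$ is non-increasing for $i\ge a-1$. Moreover $\deg Z=\sum_i\gamma_Z(i)$ and $h^1(\mathcal I_Z(d))=\sum_{i>d}\gamma_Z(i)$.

**Davis' theorem** ([Da]; see also [GLS1]). *If $\gamma_Z(i_0)=\gamma_Z(i_0+1)=k>0$ for some $i_0\ge a$, then there is a curve $G$ of degree $k$ with $\gamma_{Z\cap G}=\min(\gamma_Z,k)$.*

Let $\Omega$ generate $H^0(\omega_{\mathbb P^2}(3))$. Let $\eta$ be a rational $2$-form with no pole along $C$, and let $u$ be a germ of a section of $\mathcal O(d)$ at $z\in C$. The Poincaré residue of $u\eta/f$ is a meromorphic $1$-form on the branches of $C$ at $z$. We write $\operatorname{Res}_z(u\eta/f)$ for the sum of its residues.

The numerical part of the next lemma is essentially due to Barkats; see [GLS1].

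**Lemma 4.** *Let $Z\subset C$ be a finite scheme with $\deg Z<\lfloor s^2/4\rfloor$ and $h=h^1(\mathcal I_Z(d))>0$. Then there is a curve $G=\{g=0\}$ of degree $k<\min(s/2,d)$ with*
$$k(s-k)\le\deg(Z\cap G),\qquad h\le\tfrac12(k-1)(k-2).$$
*Every linear functional on $H^0(\mathcal O_Z(d))$ that vanishes on $H^0(\mathcal O_{\mathbb P^2}(d))$ is given by*
$$(u_z)\mapsto\sum_{z\in C}\operatorname{Res}_z(u_z\eta/f)$$
*for a unique $\eta=P\Omega/g$ with $\deg P=k-3$. In particular, $\operatorname{Res}_z(u\eta/f)=0$ for all $z\in C$ and all $u\in\mathcal I_Z(d)_z$.*

*Proof.* We have $a\le d$ and $\gamma_Z(d+1)>0$. Suppose $\gamma_Z$ were strictly decreasing on $[a,d+1]$. Then $\gamma_Z(i)\ge\min(i+1,d+2-i)$ for $0\le i\le d+1$. These numbers add up to $\lfloor s^2/4\rfloor$, a contradiction.

So there is a largest $i_0\in[a,d]$ with $\gamma_Z(i_0)=\gamma_Z(i_0+1)=:k$. Let $G$ be the curve given by Davis' theorem. Then $h^1(\mathcal I_{Z\cap G}(d))=h$, and
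$$\gamma_{Z\cap G}(i)\ge\min(i+1,\,k,\,d+2-i)\qquad(0\le i\le d+1).$$
Summing gives first $k<\lfloor s/2\rfloor$, hence $k<d$, and then $\deg(Z\cap G)\ge k(s-k)$.

Since $C$ is irreducible, $C\cap G$ is a finite complete intersection. Each functional in question factors through $Z\cap G$, and so defines a functional on $H^0(\mathcal O_{C\cap G}(d))$. By the Koszul complex, $h^1(\mathcal I_{C\cap G}(d))=h^0(\mathcal O(k-3))$.

The forms $P\Omega/g$ define functionals that vanish on $H^0(\mathcal O(d))$, by the residue theorem. The functional is non-zero for $P\ne0$, by local duality and Noether's theorem [GH, Ch. 5]. By dimension, all functionals are obtained in this way. ∎

We will also use the following elementary inequality:

$$s^2\le(s-k)^2+3k(s-k)\qquad(0\le k\le s/2). \tag{5}$$

## 3. Topological types

By Lemma 2 and (2), Theorem A follows from this more precise statement.

**Theorem A′.** *If $3(M+\ell)<(d+3)^2$ and $V\neq\emptyset$, then $V$ is irreducible, unirational and generically T-smooth.*

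For example, an ordinary $m$-fold point contributes $\frac32m(3m+1)$ to $3(M+\ell)$, whereas its contribution to (1) has order $m^4$.

Let $W$ be a component of $\mathcal J^\circ$, and let $(K,C)\in W$ be very general. It suffices to prove that the excess $h^1(\mathcal I_{Z_K}(d))$ vanishes. Indeed, over the open subset of $\mathcal K$ where it vanishes, $\mathcal J$ is the projectivization of a vector bundle. So $\mathcal J^\circ$ is then irreducible and rational, and $V$ is T-smooth at $C$.

Assume that the excess is positive. Since $\ell<s^2/6$, Lemma 4 applies. It gives a form $g_0$ of degree $k_0<s/2$ with $k_0(s-k_0)\le\ell$. It also identifies $H^1(\mathcal I_{Z_K}(d))^*$ with a space $\mathcal P\ne0$ of rational $2$-forms whose denominators divide $g_0$.

### 3.1. Excess relative to a subcluster

Differentiating the section that defines $\mathcal J$ gives a linear map $T_K\mathcal K\to H^0(\mathcal O_{Z_K}(d))$. For a subcluster $K'$, let $\mathcal P(K')\subset\mathcal P$ be the annihilator of the image of $\ker(T_K\mathcal K\to T_{K'}\mathcal K')$. If $K''\subset K'$, then $\mathcal P(K'')\subset\mathcal P(K')$.

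The tangent space at $(K,C)$ to the fibre of $\mathcal J\to\mathcal K'$ has dimension
$$\dim\mathcal K-\dim\mathcal K'+N-\ell+\dim\mathcal P(K').$$
On the other hand, $\dim W\ge\dim\mathcal K+N-\ell$. So the image of $W$ in $\mathcal K'$ has codimension at most $\dim\mathcal P(K')$. By Lemma 1 and (3), every curve $B$ of degree $b$ satisfies

$$c(B)\le\tfrac12b(b+3)+\dim\mathcal P(K_B). \tag{6}$$

### 3.2. Poles of the forms in $\mathcal P$

Let $0\ne\eta\in\mathcal P$ have a denominator of degree $k$ in lowest terms. Let $D$ and $R$ be the divisors of poles and of zeros of $\pi^*\eta$ on $X$. Write
$$D\sim kH-\sum n_qE_q,\qquad R\sim(k-3)H-\sum(n_q-1)E_q,$$
and put $T=\sum n_q(n_q-1)$.

On the surface containing $q$, let $\alpha$ and $\beta$ be the multiplicities at $q$ of the polar and zero divisors of $\eta$. The order of $\eta$ along the exceptional curve of $q$ is $\beta-\alpha+1$. Hence

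$$n_q=\min(\alpha,\beta+1). \tag{7}$$

In particular, $(n_q)$ satisfies the hypothesis of Lemma 3.

**Lemma 5.** *We have $0\le R\cdot D=k(k-3)-T$ and $k(s-k)\le\sum m_qn_q$.*

*Proof.* The first statement holds because $R$ and $D$ have no common component.

We have $\mathcal I_{Z_K}(d)=\pi_*\mathcal O_X(\tilde C)$. This sheaf surjects onto $\pi_*\mathcal O_{\tilde C}(\tilde C)$, because $R^1\pi_*\mathcal O_X=0$. By Lemma 4, $\pi^*\eta|_{\tilde C}$ therefore has zero residue against every local section of $\mathcal O_{\tilde C}(\tilde C)$. So it is a holomorphic section of $\omega_X|_{\tilde C}$.

This means $R|_{\tilde C}\ge D|_{\tilde C}$. Thus $\tilde C\cap D\subset R\cap D$ as schemes, and
$$kd-\sum m_qn_q=\tilde C\cdot D\le R\cdot D\le k(k-3).\qquad∎$$

**Lemma 6.** *Let $\eta\in\mathcal P(K')$, and let $q\in K\setminus K'$ be a free point, lying on the exceptional curve $F=\{x=0\}$. Then $\eta$ cannot have the form $x^{-\alpha}\varphi\,dx\wedge dy$ near $q$ with $\alpha\ge1$ and $\varphi$ a unit.*

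*Proof.* Suppose it does. Let $z$ be the root below $q$, and put $\xi=x^{\alpha-1}\partial_y$. Apply the flow $(x,y)\mapsto(x,y+tx^{\alpha-1})$ of $\xi$ to the branches of $(C,z)$ that pass through $q$. Leave the other branches fixed, and blow down.

The flow preserves $F$, so it preserves the intersection number of each moved branch with $F$. Hence the multiplicities at the predecessors of $q$ do not change. The point $q$ and its successors are transported by an automorphism. We obtain an equisingular family of germs $f_t$ with $f_0=f$. Their clusters, together with the unchanged clusters at the other roots, form an arc $K_t$ in $\mathcal K$. Neither $q$ nor its successors belong to $K'$, so this arc lies in a fibre of $\mathcal K\to\mathcal K'$.

Put $u=\partial_tf_t|_{t=0}$. Since $f_t$ vanishes on $Z_{K_t}$ near $z$, the tangent vector of the arc maps to the class of $-u$ in $\mathcal O_{Z_K,z}$. Hence $\operatorname{Res}_z(u\eta/f)=0$.

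We have $u=-df(\xi)$ on the moved branches, and $u=0$ on the others. So, up to a common sign, the Poincaré residue of $u\eta/f$ is $\iota_\xi\eta=-\varphi\,dx/x$ on the moved branches, and it is zero on the others. Its total residue is $\pm\varphi(q)$ times the intersection number at $q$ of $F$ with the strict transform of $C$. This is non-zero, a contradiction. ∎

### 3.3. Proof of Theorem A′

Consider the divisors $g$ of $g_0$ with the following two properties:

1. some non-zero element of $\mathcal P$ has denominator dividing $g$;
2. every element of $\mathcal P(K_g)$ has denominator dividing $g$.

Here $K_g$ is the subcluster of the curve $\{g=0\}$. The form $g_0$ has both properties. Choose such a $g$ of least degree. We claim that some non-zero $\eta\in\mathcal P$ satisfies

$$\sum m_qn_q\le k\sqrt{3M}, \tag{8}$$

in the notation of §3.2.

**Case 1: $\mathcal P(K_g)=0$.** Take $\eta$ as in property 1, and let $G$ be its polar divisor in $\mathbb P^2$.

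Let $B$ be a reduced irreducible component of $G$, of degree $b$. Then $K_B\subset K_g$, so $\mathcal P(K_B)=0$, and (6) gives $c(B)\le b(b+3)/2$. By (4), $\sum m_qe_q(B)\le b\sqrt{3M}$. Adding over the components with their multiplicities gives $\sum m_qe_q(G)\le k\sqrt{3M}$.

The divisor $D$ is the strict transform of $G$ plus an effective exceptional divisor. Intersecting with $\tilde C$ gives $\sum m_qn_q\le\sum m_qe_q(G)$. This proves (8).

**Case 2: $\mathcal P(K_g)\ne0$.** Take a general $\eta\in\mathcal P(K_g)$. Its denominator $g'$ is the least common denominator of that space. Since $\mathcal P(K_{g'})\subset\mathcal P(K_g)$, the form $g'$ has properties 1 and 2. By minimality $g'=g$, so $k=\deg g$.

Property 2 gives $\dim\mathcal P(K_g)\le(k-1)(k-2)/2$. By (6),
$$c(K_g)\le k^2+1 .$$

Call $q$ *extra* if it is a non-satellite point outside $K_g$ with $n_q=1$. We bound the number of extra points.

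By (7), $\eta$ has a pole at an extra point $q$. So $q$ is not a root. It is a free point on an exceptional curve $F$, and the polar divisor near $q$ is $\alpha F$ with $\alpha\ge1$. Lemma 6 gives $\beta\ge1$, and then (7) forces $\alpha=1$.

After blowing up $q$, the form $\eta$ vanishes along the new exceptional curve. Where this curve meets the strict transform of $F$, we again have $\alpha=1$ and $\beta\ge1$. At its other points $\eta$ is regular. By induction, $R$ meets $D$ over $q$, and no exceptional curve over $q$ is a pole of $\eta$.

It follows that no successor of $q$ is extra. So distinct extra points have disjoint preimages in $X$, and there are at most $R\cdot D=k(k-3)-T$ of them. Using $T\le k(k-3)$, we get
$$\nu+2T\le k^2+1+k(k-3)+T\le3k^2 .$$
Lemma 3 now gives (8).

**Conclusion.** By (8) and Lemma 5, $(s-k)^2\le3M$. Since $k\le k_0<s/2$, we also have $k(s-k)\le\ell$. Then (5) gives $s^2\le3(M+\ell)$, contrary to the hypothesis. ∎

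## 4. Analytic types

Assume the hypotheses of Theorem B, and put $\mu=\sum\mu_i$ and $\tau=\sum\tau_i$. By (2), $V\ne\emptyset$.

Fix a component of $V$. Let $W\subset\mathcal J^\circ$ be an irreducible component of its preimage that dominates it, and let $(K,C)\in W$ be very general. Then $\dim W\ge N-\tau$. Write $j_z=(f,f_x,f_y)$ for the Tjurina ideal at a singular point $z$.

**Lemma 7.** *Let $G$ be a curve not containing $C$, with multiplicities $e_q$. Let $\psi$ be a general linear combination of $f_x$ and $f_y$ at $z$. Then*
$$(\psi\cdot G)_z\le(C\cdot G)_z-e_z\qquad\text{and}\qquad(\psi\cdot G)_z\le\sum_{q\text{ over }z}m_qe_q,$$
*where the sum includes $q=z$.*

*Proof.* By additivity we may assume that $G$ is one branch. The first inequality follows by differentiating $f$ along a parametrization of $G$.

For the second, lift $G$ to $X$. At the point where it meets the exceptional locus, choose coordinates with $f=v^aw^b$, where $\{v=0\}$ is exceptional. The local equation of $\sum m_qE_q$ is $v^a=\partial_wf$ if $\{w=0\}$ is $\tilde C$. Otherwise it is $v^aw^b=\frac1av\,\partial_vf$. By the chain rule, it lies in $(f_x,f_y)\mathcal O_X$ in both cases. Its order along $G$ is $\sum m_qe_q$. ∎

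**Lemma 8.** *Let $B$ be a curve of degree $b$. There is a finite scheme $Z'\subset C$ containing the Tjurina scheme such that*
$$\deg Z'\le\tau+2c(B),\qquad\deg Z'\le5\mu,\qquad c(B)\le2b^2+h^1(\mathcal I_{Z'}(d)).$$

*Proof.* We may assume that $B$ is reduced. Put $K'=K_B$. Let $\Theta_z$ be the module of germs of vector fields at a singular point $z$. Let $\Theta'_z$ be the submodule of fields that lift to the blow-up of $K'$, that is, whose flows fix $K'$. Then $o=\sum_z\dim\Theta_z/\Theta'_z$ is the dimension of the orbit of $K'$ in $\mathcal K'$ under local coordinate changes, translations included.

*Step 1: we show that*

$$\dim\mathcal K'-(b-1)^2\le o\le\dim\mathcal K' . \tag{9}$$

The upper bound is clear. For the lower bound, fix a root $z$ of $K'$. Let $Y$ be the variety of pairs consisting of a cluster rooted at $z$, with the same proximities as the part of $K'$ over $z$, and a jet of high order having multiplicities exactly $e_q(B)$ at its points.

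The variety $Y$ is open in a vector bundle over the space of such clusters. It maps with finite fibres to the jets in $\mathfrak m_z$, and to the jets in $\mathfrak m_z^2$ if $B$ is singular at $z$. In either case, the contact orbit of $B$ has codimension at most $\tau(B,z)$ in that space of jets.

So the orbit of the pair $(K',B)$ has codimension at most $\tau(B,z)$ in $Y$. The same bound follows for the codimension of the orbit of the cluster. Since $\sum_z\tau(B,z)\le(b-1)^2$, we obtain (9).

*Step 2: the scheme $Z'$.* Define $Z'$ by the ideals $I'_z=(f)+\Theta'_z(f)\subset j_z$. The flow of a vector field tangent to $C$ fixes $K$, so such a field lies in $\Theta'_z$. Hence $\Theta_z/\Theta'_z\cong j_z/I'_z$, and $\deg Z'=\tau+o$.

By (3), $o\le2c(B)$. By Lemma 2, $o\le\dim\mathcal K\le\ell\le4\mu$. This gives the two bounds on $\deg Z'$.

*Step 3: the dimension count.* The reduced fibre of $W\to\mathcal K'$ is smooth at $(K,C)$ and is immersed in $|dH|$ there. Along an arc in this fibre the analytic types are constant. So locally $f_t=w_t\cdot(f\circ\phi_t)$, with units $w_t$ and coordinate changes $\phi_t$ that fix $K'$. Thus $\partial_tf_t|_{t=0}\in H^0(\mathcal I_{Z'}(d))$.

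The fibre therefore has dimension at most $N-\tau-o+h^1(\mathcal I_{Z'}(d))$. Since $\dim W\ge N-\tau$, Lemma 1 gives
$$o\le\tfrac12b(b+3)+\rho(K')+h^1(\mathcal I_{Z'}(d)).$$
Now use (9), (3) and $\frac12b(b+3)+(b-1)^2\le2b^2$. ∎

**Proposition 9.** *Every curve $B$ of degree $b$ satisfies $c(B)\le\frac52b^2$.*

*Proof.* Suppose not. Since $c(B)\le c(K)$, there is a counterexample $B$ of largest degree $b$. Lemma 8 gives a scheme $Z'$ with $h=h^1(\mathcal I_{Z'}(d))>b^2/2$ and $\deg Z'\le s^2/32$.

Let $G$ be the curve of degree $k$ given by Lemma 4. From $k(s-k)\le s^2/32$ and $k<s/2$ we get $k<s/30$. From $h<k^2/2$ we get $k>b$, and then $c(B)\le\frac52k^2$ by Lemma 8. By the maximality of $b$, also $c(G)\le\frac52k^2$.

Let $\lambda_z$ be the length at $z$ of the intersection of $G$ with the Tjurina scheme, and let $\lambda=\sum\lambda_z$. Then

$$\lambda\ge\deg(Z'\cap G)-2c(B)\ge k(s-6k)>\tfrac45ks . \tag{10}$$

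Let $e_z$ be the multiplicity of $G$ at the singular point $z$, and let $c_z$ be the contribution of $z$ to $c(G)$. We have $\lambda_z\le(\psi\cdot G)_z$. So the first inequality of Lemma 7, Bézout's theorem and (10) give
$$\sum e_z\le kd-\lambda\le6k^2 .$$

Next use the second inequality of Lemma 7, then Lemma 3 for the indicator function of $K_G$, and then Lemma 2. This gives
$$\lambda_z\le e_z\sum_{q\in K_G\text{ over }z}m_q\le e_z\sqrt{8\mu_zc_z}.$$
Also $\lambda_z\le\mu_z$. Hence
$$\lambda_z^2=\lambda_z^{4/3}\lambda_z^{2/3}\le2\mu_z^{5/3}e_z^{2/3}c_z^{1/3}\le\tfrac23\,\mu_z^{5/3}(2e_z+c_z).$$
By Cauchy–Schwarz,
$$\lambda^2\le\tfrac23\cdot\tfrac{d^2}{16}\cdot\left(12+\tfrac52\right)k^2=\tfrac{29}{48}\,d^2k^2<\tfrac{16}{25}\,s^2k^2 .$$
This contradicts (10). ∎

### Proof of Theorem B

Apply Proposition 9, (4) and $M\le8\mu$ to each component of a curve $G$ of degree $k$. We obtain

$$\sum m_qe_q(G)\le6k\sqrt\mu . \tag{11}$$

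Following [GLS1], define $Z^a\subset C$ by the ideals $\{u: u,u_x,u_y\in j_z\}$. These ideals contain $j_z^2$, and $\deg Z^a\le3\tau\le3\mu$.

Suppose that $h^1(\mathcal I_{Z^a}(d))>0$, and take $G$ from Lemma 4. Since $\psi^2\in j_z^2$, Lemma 7 and (11) give
$$k(s-k)\le\deg(Z^a\cap G)\le12k\sqrt\mu .$$
By (5), $s^2\le144\mu+9\mu<d^2$, which is absurd. So $h^1(\mathcal I_{Z^a}(d))=0$ for a very general member of every component of $V$. In particular, $V$ is generically T-smooth.

Now consider the irreducible variety of $r$-tuples of distinct points, each equipped with a high-order jet of local coordinates. Fixed normal forms of the $S_i$ define over it flat families of Tjurina schemes and of schemes $Z^a$. Over the open set where $h^1(\mathcal I_{Z^a}(d))=0$, the curves of degree $d$ containing $Z^a$ form a projective bundle.

Let $U$ be the open subset of this bundle where the curve is reduced and irreducible, with total Tjurina number at most $\tau$. Such a curve has exactly the prescribed Tjurina scheme. By the Mather–Yau theorem [MY], the Tjurina algebra determines the analytic type, so the curve belongs to $V$.

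The image of $U$ is irreducible and contains a very general member of every component of $V$. Hence $V$ is irreducible. ∎

## 5. Proof of Theorem C

Put $f_0=x^{n^2}+y^{2n}$. Its Milnor and Tjurina numbers are $\mu=\tau=(n^2-1)(2n-1)<2n^3$. The two inequalities in the theorem follow, since $5\cdot2^{5/3}<16$.

### A component of the expected dimension

We use a vanishing theorem of Shustin [Sh, §2.1]. Let $Z\subset\mathbb P^2$ be a finite scheme that is not curvilinear and is general in its isomorphism class. Then $h^1(\mathcal I_Z(i))=0$ for $i\ge\frac4{\sqrt3}\sqrt{\deg Z}-2$.

Let $Z$ be a general union of $r$ schemes isomorphic to the one defined by $\mathfrak m\cdot(x^{n^2},y^{2n})$. Then $\deg Z=r(2n^3+2)\le11d^2/n^2$, so $h^1(\mathcal I_Z(d-2))=0$. By Castelnuovo–Mumford regularity, $\mathcal I_Z(d-1)$ is globally generated.

Choose a form $F$ of degree $d$ that restricts to $f_0$ on each component of $Z$. At each of the $r$ points, every member of $F+H^0(\mathcal I_Z(d))$ has the form $\text{unit}\cdot x^{n^2}+\text{unit}\cdot y^{2n}$, and so has type $S$.

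The linear system spanned by these forms has no other base points and is not composed with a pencil. By Bertini's theorems, its general member lies in $V_d(r\cdot S)$. The Tjurina scheme of this member is contained in $Z$. So the family is smooth of dimension $N-r\tau$ there.

### A component of larger dimension

We start with a local count in a space of jets of high order. The contact orbit of $f_0$ consists of the jets $w\,(u^{n^2}+v^{2n})$, where $w$ is a unit and $(u,v)$ are local coordinates. It has codimension $\tau+2$.

In the contact group, impose the conditions
$$u\in(x,y^n),\qquad v\in(y,x^n).$$
They define an irreducible subvariety of codimension $2n-2$. Let $Y$ be the closure of its image in the orbit. All fibres of the orbit map have the same dimension, so $Y$ has codimension at most $2n-2$ in the orbit.

Under these conditions, both $u^{n^2}$ and $v^{2n}$ lie in the ideal $L=(x^{n^2},y^n)$, which has colength $n^3$. Hence

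$$Y\subset L,\qquad\operatorname{codim}_LY\le\tau+2n-n^3 . \tag{12}$$

Now take general forms $A$ and $B$ of degrees $nt$ and $5nt$. They meet transversally in $r$ points, and at each point we use them as local coordinates $x$ and $y$. Put $\kappa=\deg B^n=5n^2t$, so that $rn^3=d\kappa$ and $2\kappa<d$. Consider the linear system
$$\Lambda=\mathbb P\{\,cA^{n^2}+B^nQ\ :\ c\in\mathbb C,\ \deg Q=d-\kappa\,\}.$$
Its dimension is
$$\dim\Lambda=\binom{d-\kappa+2}{2}=N-d\kappa+\binom{\kappa-1}{2}.$$

The system $\Lambda$ contains the curve $C_0=\{A^{n^2}+B^{2n}Q_0=0\}$, where $Q_0$ is general of degree $d-2\kappa$. By Bertini's theorems, $C_0$ is irreducible and is smooth away from the $r$ points. At each of these points its jet lies in $Y$, as one sees by taking $u=x$ and $v=yQ_0^{1/2n}$.

The jets of all members of $\Lambda$ at the $r$ points lie in the linear space $L$. By (12), the locus of members whose $r$ jets all lie in $Y$ has dimension at $C_0$ at least
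$$\dim\Lambda-r(\tau+2n-n^3)=N-r\tau+\binom{\kappa-1}{2}-2nr .$$

Near $C_0$, these curves are irreducible. They have no further singular points, by semicontinuity of the total Tjurina number. So they belong to $V_d(r\cdot S)$. Finally,
$$\binom{5n^2t-1}{2}>10n^2t^2=2nr .$$
Thus $V_d(r\cdot S)$ also has a component of dimension greater than $N-r\tau$. ∎

## References

[CA] E. Casas-Alvero, *Singularities of Plane Curves*, Cambridge University Press, 2000.

[CD] C. Ciliberto, Th. Dedieu, On the irreducibility of Severi varieties on K3 surfaces, arXiv preprint, 2018.

[Da] E. D. Davis, 0-dimensional subschemes of $\mathbb P^2$: new application of Castelnuovo's function, *Ann. Univ. Ferrara* 32 (1986).

[GH] P. Griffiths, J. Harris, *Principles of Algebraic Geometry*, Wiley, 1978.

[GLS1] G.-M. Greuel, C. Lossen, E. Shustin, Castelnuovo function, zero-dimensional schemes and singular plane curves, *J. Algebraic Geom.* 9 (2000); arXiv:math/9903179.

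[GLS2] G.-M. Greuel, C. Lossen, E. Shustin, The variety of plane curves with ordinary singularities is not irreducible, *Int. Math. Res. Not.* 2001, no. 11.

[GLS3] G.-M. Greuel, C. Lossen, E. Shustin, Equisingular families of projective curves, arXiv:math/0612310.

[GLS4] G.-M. Greuel, C. Lossen, E. Shustin, *Introduction to Singularities and Deformations*, Springer, 2007.

[Ha] J. Harris, On the Severi problem, *Invent. Math.* 84 (1986).

[Ke] T. Keilen, Irreducibility of equisingular families of curves, *Trans. Amer. Math. Soc.* 355 (2003), 3485–3512; improved conditions in arXiv:math/0212090.

[KP] S. Kleiman, R. Piene, Enriques diagrams, arbitrarily near points, and Hilbert schemes, arXiv:0905.2169.

[MY] J. Mather, S. S.-T. Yau, Classification of isolated hypersurface singularities by their moduli algebras, *Invent. Math.* 69 (1982).

[Ro] J. Roé, Varieties of clusters and Enriques diagrams, arXiv:math/0108023.

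[Sh] E. Shustin, Analytic order of singular and critical points, *Trans. Amer. Math. Soc.* 356 (2004); arXiv:math/0209043.
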